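\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{asptn}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
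\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Topological Edge States of BCS Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the BCS functional on large domains in $\BR^2$ with Dirichlet boundary conditions, for radial attractions that favor Cooper pairs of angular momentum $\ell\neq0$.
We prove that at weak coupling and at all temperatures $0\le T<T_c$, every minimizer is a topological superconductor.
It breaks time reversal symmetry and has a single chirality in the bulk.
The bulk gap of its self-consistent Bogoliubov-de Gennes operator is filled by states localized at the boundary, which carry a current quantized by $\ell$.
For spin-polarized fermions this covers every bounded radial attraction of finite range and all but a discrete set of positive chemical potentials.
\end{abstract}

\tableofcontents

\section{Introduction and Results}
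This paper concerns the boundary of a two-dimensional superconductor in Bardeen-Cooper-Schrieffer theory when the Cooper pairs carry angular momentum.
For $s$-wave pairs, a boundary can raise the critical temperature \cite{SB}.
This was proved for the half-line by Hainzl, Roos and Seiringer \cite{HRS}, and for half-spaces and quadrants by Roos and Seiringer \cite{RS1,RS2}.
These works use the linearization at the normal state, and the relative size of the effect tends to zero with the coupling.
For pairs of angular momentum $\ell\neq0$, a case excluded in \cite{RS1}, the boundary is predicted to have a much stronger effect.
The system should choose a chiral state such as $p+ip$ or $d+id$, and its energy gap should close at the boundary, along which a net number of $\ell$ quasi-particle branches travel in one direction \cite{Volovik,SMF,RG}.
This is the basic example of a topological superconductor; see \cite{Ramshaw} for the experimental situation.

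Two parts of this picture have been studied mathematically.
Deuchert, Geisinger, Hainzl and Loss \cite{DGHL} proved that for periodic singlet states and temperatures in an interval below $T_c$, the minimizers of the BCS functional are chiral and translation invariant.
For a \emph{prescribed} operator with a gapped bulk, edge states follow from the bulk-edge correspondence \cite{KRS,EG,EGS}, which is also known for curved interfaces and for general boundary problems \cite{DZ,Bal}.
In a superconductor, however, the operator is determined by a non-convex variational problem.
Its gap function is unknown near the boundary, and in the interior it could have vortices, or walls between the two chiralities.
A wall across the sample has an energy of the same order as the boundary itself, carries its own states in the gap, and reverses the edge current.
For non-chiral pairing, self-consistency is in fact expected to change the edge spectrum drastically \cite{HLF}.
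Here, we prove the prediction for all minimizers of the full BCS functional on large smooth domains, down to zero temperature.
To our knowledge, topological edge states have not been derived rigorously from the BCS variational principle before.

Let $\Omega\subset\BR^2$ be open, bounded and connected, with smooth boundary, and let $\Omega_L=L\Omega$.
Let $h=-\nabla^2-\mu$ on $L^2(\Omega_L)$ with Dirichlet boundary conditions.
A BCS state is an operator
\begin{equation}
0\le\Gamma=\begin{pmatrix}\gamma&\alpha\\ \alpha^*&1-\overline\gamma\end{pmatrix}\le1,\qquad \alpha(y,x)=\eta\,\alpha(x,y),\qquad \Tr(1-\nabla^2)\gamma<\infty,
\end{equation}
on $L^2(\Omega_L;\mathbb C^2)$.
The sign $\eta=1$ describes spin singlet pairs, and $\eta=-1$ describes spin-polarized fermions.
At temperature $T\ge0$ and coupling $\lambda>0$ the BCS functional \cite{HS,FHSS} is
\begin{equation}
\cF(\Gamma)=\Tr h\gamma+T\Tr\Gamma\ln\Gamma-\lambda\iint_{\Omega_L^2}V(x-y)|\alpha(x,y)|^2\dd x\dd y .
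\end{equation}
For bounded $V$ it has minimizers, by the direct method and compactness of the resolvent of $h$.
For each $L$ let $\Gamma_L$ be any one of them.
Its gap function and its Bogoliubov-de Gennes operator are
\begin{equation}
\Delta_L(x,y)=-2\lambda V(x-y)\alpha_L(x,y),\qquad H_L=H_{\Delta_L},\qquad\text{where}\quad H_\Delta=\begin{pmatrix}h&\Delta\\ \Delta^*&-h\end{pmatrix}.
\end{equation}
The eigenvalues of $H_L$ are the quasi-particle energies.

At weak coupling, the pairing channel is selected by the restriction of $V$ to the Fermi circle \cite{FHNS}.
This is the operator $\mathcal V_\mu$ of \cite{RS1}.
In terms of Bessel functions, its eigenvalue for angular momentum $\pm k$ is
\begin{equation}
e_k=\frac1{2\pi}\int_{\BR^2}V(r)J_k(\sqrt\mu|r|)^2\dd r .
\end{equation}

\begin{asptn}\label{ass}
Let $\mu>0$ and $\eta\in\{1,-1\}$, and suppose that
\begin{enumerate}[(i)]
\item $V\ge0$ is radial, bounded and compactly supported, and is not almost everywhere zero,
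\item among the integers $k\ge0$ with $(-1)^k=\eta$, the number $e_k$ is maximal for exactly one $k=\ell$, and $\ell\neq0$.
\end{enumerate}
\end{asptn}

\begin{rem}
For $\eta=-1$ and any $V$ as in (i), condition (ii) holds for all $\mu$ outside a discrete subset of $(0,\infty)$.
Indeed, the $e_k$ are positive and analytic in $\sqrt\mu$, they vanish to different orders at $\mu=0$, and they tend to zero locally uniformly as $k\to\infty$.
For small $\mu$ one has $\ell=1$.
It does not matter that $e_0$ may be larger than $e_\ell$.
For $\eta=1$, a potential concentrated near $\sqrt\mu|r|=3$ gives $\ell=2$.
\end{rem}

Write $\xi(p)=p^2-\mu$ and $\widehat D(p)=\int D(r)e^{-ip\cdot r}\dd r$, and let $\varphi$ denote the polar angle.
The critical temperature $T_c(\lambda)>0$ is the value of $T$ at which $\xi/\tanh(\xi/2T)-\lambda V$, acting on functions of parity $\eta$ on $\BR^2$, has lowest eigenvalue zero.
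Lemma~\ref{lem:bulk} provides a $\lambda_0>0$ and, for $0<\lambda<\lambda_0$ and $0\le T<T_c(\lambda)$, a solution $D_+$ of the translation invariant gap equation
\begin{equation}\label{gapeq}
D_+=\lambda VK^{-1}D_+,\qquad K(p)=\frac{E(p)}{\tanh(E(p)/2T)},\qquad E(p)=\sqrt{\xi(p)^2+|\widehat D_+(p)|^2},
\end{equation}
which is $e^{i\ell\varphi}$ times a real radial function.
Its energy gap $\Xi=\min E$ is positive.
The time reversed solution is $D_-=\overline{D_+}$.
Our first result is that every minimizer chooses one of the two.

\begin{thm}\label{thm1}
Under Assumption~\ref{ass}, let $0<\lambda<\lambda_0$ and $0\le T<T_c(\lambda)$.
There are signs $\sigma_L=\pm$ such that for every $R>0$
\begin{equation}
\lim_{L\to\infty}\frac1{|\Omega_L|}\int_{\Omega_L}\bigg[\min_{\theta\in\BR}\int_{|X'-X|<R}\int_{\BR^2}\big|\Delta_L(X'+\tfrac r2,X'-\tfrac r2)-e^{i\theta}D_{\sigma_L}(r)\big|^2\dd r\dd X'\bigg]\dd X=0,
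\end{equation}
where $\Delta_L$ is extended by zero.
\end{thm}

Since $\overline{\Gamma_L}$ is a minimizer with the opposite sign, time reversal symmetry is spontaneously broken.
Our main result describes the spectrum of $H_L$ inside the bulk gap.
Let $d(x)=\dist(x,\BR^2\setminus\Omega_L)$, and orient $\partial\Omega$ so that $\Omega$ lies to its left.

\begin{thm}\label{thm2}
In the setting of Theorem~\ref{thm1} the following holds.
\begin{enumerate}[(i)]
\item For every $u\in C_c^\infty(-\Xi,\Xi)$ and every vector field $a\in C_c^\infty(\BR^2;\BR^2)$, as $L\to\infty$,
\begin{equation}\label{current}
\frac1L\sum_{j=1}^2\Tr\Big(u(H_L)\,a_j(x/L)\,i[H_L,x_j]\Big)=-\frac{\sigma_L\ell}{2\pi}\int_\BR u(E)\dd E\oint_{\partial\Omega}a\cdot\mathrm dx+o(1).
\end{equation}
\item There is a $c>0$ such that for every compact interval $I\subset(-\Xi,\Xi)$ and all large $L$,
\begin{equation}
c|I|L\le\Tr 1_I(H_L)\le C_IL .
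\end{equation}
\item These states are localized at the boundary, in the sense that
\begin{equation}
\lim_{W\to\infty}\limsup_{L\to\infty}\frac1L\Tr\big(1_{d>W}\,1_I(H_L)\big)=0 .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The trace in \eqref{current} is a finite sum over eigenfunctions, and $i[H_L,x]$ is the velocity.
Thus the current density of the states in the gap converges, after rescaling, to a uniform current along $\partial\Omega$.
Its strength is $\ell/2\pi$ per unit energy, whatever the shape of the sample and the gap function near the boundary.
Up to a sign convention, $\sigma_L\ell$ is the Chern number of the bulk state, see \eqref{chern}.
For $\eta=-1$ and $\ell=1$, \eqref{current} is the current of the chiral Majorana mode of \cite{RG}.
\end{rem}

\begin{rem}
Weak coupling is used only to prove Lemma~\ref{lem:bulk}.
Both theorems hold for any $\lambda$ and $T$ for which the conclusion of that lemma is true.
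We do not control the phase $\theta$ over macroscopic distances, and we do not determine the dispersion relation of the edge states.
\end{rem}

The proof rests on an exact formula which writes the free energy as a quadratic form plus a non-negative remainder, both of which vanish on the chiral states.
Convexity in the square of the Bogoliubov-de Gennes operator was used for the Hubbard model by Bach, Lieb and Solovej \cite{BLS}.
We use a symmetrically weighted square, which respects the exchange symmetry of the pairs and therefore does not see the forbidden channels.
The formula bounds the total amount of defects by $O(L)$.
To improve this to $o(L)$ in the interior, we build a competitor which keeps the unknown boundary layer of the minimizer, time reverses parts of it, and has a perfect interior.
The edge current is then computed from a real-space trace identity, in the spirit of \cite{EG,Kitaev}.

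Section~\ref{sec:pre} reduces the problem to a functional of the gap function.
The translation invariant state is constructed in Section~\ref{sec:bulk}, and the formula for the free energy is derived in Section~\ref{sec:energy}.
Sections~\ref{sec:thm1} and~\ref{sec:thm2} prove Theorems~\ref{thm1} and~\ref{thm2}.
The locality estimates used along the way are proved in Section~\ref{sec:aux}.

\section{Preliminaries}\label{sec:pre}
We choose the unit of length so that $V(r)=0$ for $|r|>1$.
Constants $c,C>0$ never depend on $L$ or on the choice of minimizer.
Outside Section~\ref{sec:bulk} they may depend on $\lambda$ and $T$.
We write $\jp x=(1+|x|^2)^{1/2}$, and $\|\cdot\|_2$ for the Hilbert-Schmidt norm.
For $z\in\BZ^2$ let $C_z$ be the unit square centered at $z$, let $1_z$ be its characteristic function, and let $C_z^*$ be the concentric square of side $3$.

Let $\nu=T\sum_{n\in\BZ}\delta_{(2n+1)\pi T}$ for $T>0$, and $\mathrm d\nu=\mathrm d\omega/2\pi$ for $T=0$. Then
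\begin{equation}\label{mats}
\frac12\int\ln\Big(1+\frac{x^2}{\omega^2}\Big)\dd\nu(\omega)=T\ln\cosh\frac x{2T},\qquad 2\int\frac{\mathrm d\nu(\omega)}{x^2+\omega^2}=\frac{\tanh(x/2T)}x .
\end{equation}
Here and in \eqref{gapeq}, expressions at $T=0$ are understood as limits.
For a Hilbert-Schmidt operator $\Delta$ on $L^2(\Omega_L)$ with $\Delta(y,x)=\eta\Delta(x,y)$, put $\bD=H_\Delta-H_0$ and
\begin{equation}
\cG_\Delta(\Gamma)=\Tr h\gamma+T\Tr\Gamma\ln\Gamma+\re\Tr\Delta^*\alpha,\qquad\cP(\Delta)=\inf_\Gamma\cG_\Delta(\Gamma).
\end{equation}
The resolvent of $H_0$ is Hilbert-Schmidt, so the determinant in the following standard lemma is well defined.
Let $n_T(x)=(1+e^{x/T})^{-1}$.

\begin{lemma}\label{lem:gibbs}
We have
\begin{equation}\label{det}
\cP(\Delta)-\cP(0)=-\frac12\int\ln\big|\det\big(1+\bD(H_0-i\omega)^{-1}\big)\big|\dd\nu(\omega).
\end{equation}
A minimizer $\Gamma$ of $\cG_\Delta$ equals $n_T(H_\Delta)$ if $T>0$, and satisfies $1_{H_\Delta<0}\le\Gamma\le1_{H_\Delta\le0}$ if $T=0$.
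\end{lemma}

Let $\fh$ be the space of $L^2$ functions of parity $\eta$ on the unit disc.
A \emph{field} is a function $\psi:\BR^2\to\fh$ such that $\|\psi\|_z:=\|\psi\|_{L^2(C_z;\fh)}$ is bounded in $z$.
We identify it with the kernel $\psi(x,y)=\psi(\frac{x+y}2)(x-y)$, and define
\begin{equation}
\Delta_\psi(x,y)=-2\sqrt{\lambda V(x-y)}\,\psi(x,y),\qquad F(\psi)=\iint_{\Omega_L^2}|\psi|^2+\cP(\Delta_\psi),
\end{equation}
where $\Delta_\psi$ is restricted to $\Omega_L^2$.
Since $\Delta_\psi$ has finite range, $\|\Delta_\psi\|\le C\sup_z\|\psi\|_z$.

\begin{lemma}\label{lem:apriori}
The field $\psi_L=\sqrt{\lambda V}\alpha_L$, extended by zero, minimizes $F$.
Moreover, $\Delta_{\psi_L}=\Delta_L$ and $\sup_z\|\psi_L\|_z\le C$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:gibbs}}
First compress all operators to the finite-dimensional range of $1_{h\le N}$.
There, up to a constant,
$2\cG_\Delta=\Tr H_\Delta\Gamma+T\Tr[\Gamma\ln\Gamma+(1-\Gamma)\ln(1-\Gamma)]$.
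This is minimized by $n_T(H_\Delta)$, which is a BCS state, and \eqref{det} follows from \eqref{mats}.
The relative entropy inequality \cite[Lemma 1]{FHSS} and its limit $T\to0$ state that
\begin{equation}\label{relent}
\cG_\Delta(\Gamma)-\cP(\Delta)\ge\frac12\Tr\frac{H_\Delta}{\tanh(H_\Delta/2T)}\big(\Gamma-n_T(H_\Delta)\big)^2 .
\end{equation}

Now let $N\to\infty$.
For the compressions $\Gamma_N$ of a state $\Gamma$, the linear terms converge, and Fatou's lemma for the entropy gives $\limsup\cG_\Delta(\Gamma_N)\le\cG_\Delta(\Gamma)$.
Hence the compressed infima converge to $\cP(\Delta)$.
The determinants converge for each $\omega\ne0$.
Their logarithms are $O(\omega^{-2})$ for large $\omega$, uniformly in $N$, because $\bD(H_0-i\omega)^{-1}$ is traceless.
For bounded $\omega$ their derivatives are $O(|\omega|^{-1})$.
Dominated convergence gives \eqref{det}.
If $\Gamma$ is a minimizer, the left side of \eqref{relent} tends to zero for $\Gamma_N$.
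By strong resolvent convergence, $\Gamma=n_T(H_\Delta)$ on the orthogonal complement of $\ker H_\Delta$, and on the whole space if $T>0$.\qed

\subsection{Proof of Lemma~\ref{lem:apriori}}
For every state and every field,
\[
\cG_{\Delta_\psi}(\Gamma)+\iint_{\Omega_L^2}|\psi|^2=\cF(\Gamma)+\iint_{\Omega_L^2}|\psi-\sqrt{\lambda V}\alpha|^2 .
\]
Thus $\psi_L$ minimizes $F$ and $\Gamma_L$ minimizes $\cG_{\Delta_L}$.
Let $\Theta=1+T+\|\Delta_L\|$.
By Lemma~\ref{lem:gibbs}, $\Gamma_L\le2n_\Theta(H_L)$.
With $\cR,\cR_0$ the resolvents of $H_L,H_0$ at $i\omega$,
\[
n_\Theta(H_L)-n_\Theta(H_0)=\Theta\sum_{\omega\in\pi\Theta(2\BZ+1)}\big(\cR_0\bD\cR_0-\cR_0\bD\cR\bD\cR_0\big).
\]
The first summand is off-diagonal.
The Dirichlet heat kernel is dominated by the free one, so $\Tr1_zn_\Theta(h)\le C\Theta$, and $\|1_z\cR_0\|_2^2\le C/|\omega|$ for $|\omega|\ge1$.
Therefore
\[
\Tr1_z\gamma_L\le C\Theta+C\Theta\|\Delta_L\|^2\sum_\omega\omega^{-2}\le C\Theta .
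\]
Since $\alpha_L\alpha_L^*\le\gamma_L$, we obtain $\sup_z\|\psi_L\|_z^2\le C\Theta\le C(1+\sup_z\|\psi_L\|_z)$, and the claim follows.\qed

\section{The Translation Invariant State}\label{sec:bulk}
Let $\psi_*\in\fh$ be $e^{i\ell\varphi}$ times a real radial function, and let $D_+=-2\sqrt{\lambda V}\psi_*$.
Then $\rho(p)=|\widehat D_+(p)|^2$ is radial and smooth, with bounded derivatives.
With $E$ and $K$ as in \eqref{gapeq}, define
\begin{equation}\label{defg}
g_\omega(p)=\big(E(p)^2+\omega^2\big)^{-1/2},\qquad M_q(k)=2\int g_\omega(k+\tfrac q2)\,g_\omega(k-\tfrac q2)\dd\nu(\omega).
\end{equation}
The function $M_q$ is even in $k$, so $A_q=\lambda V^{1/2}M_q(-i\nabla)V^{1/2}$ acts on $\fh$.
By \eqref{mats} we have $M_0=1/K$, so $A_0\psi_*=\psi_*$ implies \eqref{gapeq}.
Let $\Pi$ be the orthogonal projection onto the span of $\psi_*$ and $\overline{\psi_*}$.

\begin{lemma}\label{lem:bulk}
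Under Assumption~\ref{ass} there is a $\lambda_0>0$ such that for $0<\lambda<\lambda_0$ and $0\le T<T_c(\lambda)$ one can choose $\psi_*$ with the following properties.
\begin{enumerate}[(i)]
\item $\widehat D_+$ does not vanish on the circle $p^2=\mu$, and $A_0\psi_*=\psi_*$.
\item For all $q\in\BR^2$, as operators on $\fh$,
\begin{equation}\label{stab}
c\big(1-\Pi+\min\{q^2,1\}\big)\le1-A_q\le C_{\lambda,T}\big(1-\Pi+\min\{q^2,1\}\big).
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:bulk}(i)}
We start with the usual weak coupling expansion \cite{FHNS}.
Let $K>0$ be any continuous radial function with $K\ge|\xi|$, and let $A=\lambda V^{1/2}K^{-1}V^{1/2}$ act on all $L^2$ functions $\phi$ on the unit disc.
The function $\widehat{V^{1/2}\phi}$ and its gradient are bounded by $C\|\phi\|$.
Replacing its argument $p$ by $\sqrt\mu\,p/|p|$ for $p^2<2\mu$, and dropping the region $p^2>2\mu$, we obtain
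\begin{equation}\label{expansion}
\|A-\lambda mO\|\le C\lambda,\qquad m=\int_0^{\sqrt{2\mu}}\frac{t\dd t}{K(t)},\qquad\langle\phi,O\phi\rangle=\frac1{4\pi^2}\int_{\mathbb S^1}\big|\widehat{V^{1/2}\phi}(\sqrt\mu e)\big|^2\dd e .
\end{equation}
In the sector of angular momentum $k$, the operator $O$ has rank one and eigenvalue $e_{|k|}$.

Take first $K=\xi/\tanh(\xi/2T)$.
At $T=T_c$ the largest eigenvalue of $A$ on $\fh$ is $1$.
By \eqref{expansion} and Assumption~\ref{ass}, for small $\lambda$ it lies in the sectors $\pm\ell$.
For $0<T<T_c$ these sectors therefore contain an eigenvalue larger than $1$.
On the functions $\phi$ that are $e^{i\ell\varphi}$ times a real radial function, consider
\[
\cE^{\rm ti}(\phi)=\|\phi\|^2-\frac12\int_{\BR^2}\int_{|\xi(p)|}^{E_\phi(p)}\tanh\frac x{2T}\dd x\,\frac{\mathrm dp}{4\pi^2},\qquad E_\phi^2=\xi^2+4\lambda\big|\widehat{V^{1/2}\phi}\big|^2 .
\]
The integral is weakly continuous, and it is bounded by $C\sqrt\lambda\|\phi\|+C\lambda\|\phi\|^2$.
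Hence there is a minimizer $\psi_*$, and $\|\psi_*\|\le C$.
For $T>0$ the quadratic part of $\cE^{\rm ti}$ is $\langle\phi,(1-A)\phi\rangle$, and $\cE^{\rm ti}$ is increasing in $T$.
Thus $\psi_*\ne0$ for all $0\le T<T_c$.

From now on $K$ is given by \eqref{gapeq}.
Varying the norm of $\psi_*$ gives
\[
\|\psi_*\|^2=\frac\lambda{4\pi^2}\int K^{-1}\big|\widehat{V^{1/2}\psi_*}\big|^2\dd p .
\]
If $\widehat D_+$ vanished on the Fermi circle, the right side would be at most $C\lambda\|\psi_*\|^2$, which is impossible.
Hence $K>0$.
Since $K$ is radial, the Euler-Lagrange equation is $A_0\psi_*=\psi_*$.\qed

\subsection{Proof of Lemma~\ref{lem:bulk}(ii)}
The operator $A$ has the eigenvalue $1$ in the sector $\ell$, so \eqref{expansion} gives $\lambda me_\ell=1+O(\lambda)$.
Consequently
\begin{equation}\label{gap0}
\|A\|\le C,\qquad 1-A_0\ge c(1-\Pi)\quad\text{on }\fh,
\end{equation}
and $\psi_*/\|\psi_*\|$ is within $O(\lambda)$ of a normalized eigenfunction of $O$ with eigenvalue $e_\ell$.
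In particular,
\begin{equation}\label{fermi}
\big|\widehat{V^{1/2}\psi_*}(p)\big|\ge c\|\psi_*\|\qquad\text{for }|\xi(p)|\le c .
\end{equation}
Let $\delta=\sqrt\lambda\|\psi_*\|$.
Then $\rho+|\nabla\rho|\le C\delta^2$ and $K\ge c(|\xi|+\delta+T)$.
Hence $c/\lambda\le m\le C\ln(2+(\delta+T)^{-1})$, and so
\begin{equation}\label{small}
\delta+T\le Ce^{-c/\lambda}.
\end{equation}
Below, a subscript $\pm$ denotes evaluation at $k\pm q/2$.

\textbf{Case $|q|\ge\lambda$:}
By the Schwarz inequality, $M_q\le(K_+K_-)^{-1/2}\le|\xi_+\xi_-|^{-1/2}$.
The region where both $|\xi_\pm|\ge\mu$ contributes at most $C\lambda$ to $\|A_q\|$.
The remaining region contributes at most $C\lambda$ times the integral of $M_q$ over it.
By symmetry let $|\xi_+|\le|\xi_-|$.
Since $\xi_+-\xi_-=2k\cdot q$, we then have $M_q\le|\xi_+|^{-3/4}|k\cdot q|^{-1/4}$.
Use polar coordinates for $k+q/2$, and note that $\int_0^{2\pi}|\cos\varphi-t|^{-1/4}\dd\varphi$ is bounded uniformly in $t$.
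This bounds the integral by $C|q|^{-1/4}$.
Thus $0\le A_q\le C\lambda(1+|q|^{-1/4})\le1/2$ for small $\lambda$, which gives \eqref{stab}.

\textbf{Case $|q|\le\lambda$:}
Write
\[
M_q=\tfrac12\big(K_+^{-1}+K_-^{-1}\big)-N_q,\qquad N_q=\int(g_{\omega,+}-g_{\omega,-})^2\dd\nu(\omega),
\]
and let $\cN_q=\lambda V^{1/2}N_qV^{1/2}$.
The first term contributes $\langle\phi_c,A\phi_c\rangle+\langle\phi_s,A\phi_s\rangle$ to $\langle\phi,A_q\phi\rangle$, where $\phi_c=\cos(q\cdot r/2)\phi$ and $\phi_s=\sin(q\cdot r/2)\phi$.
By \eqref{gap0},
\begin{equation}\label{Aq}
\|A_q-A_0+\cN_q\|\le Cq^2,\qquad0\le\cN_q\le C .
\end{equation}
Since $|\nabla g_\omega|\le C_{\lambda,T}\jp\omega^{-1}$, we also have $\cN_q\le C_{\lambda,T}q^2$, and the upper bound in \eqref{stab} follows.

For the lower bound let $t=4(1+\sqrt\mu)\lambda$, and restrict to $t\le\xi(k)\le2t$ and $\lambda\le\omega\le2\lambda$.
Then $t/2\le\xi_\pm\le3t$.
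On this interval the derivative of $g_\omega$ with respect to $\xi$ is $-(\xi+\frac12\partial_\xi\rho)g_\omega^3\le-c\lambda^{-2}$, by \eqref{small}.
Also by \eqref{small}, $\nu([\lambda,2\lambda])\ge c\lambda$.
Therefore $N_q(k)\ge c\lambda^{-3}(k\cdot q)^2$ on an annulus of area $\pi t$.
For all $a_\pm\in\mathbb C$ and all $\varphi_0$,
\[
\int_0^{2\pi}\cos^2(\varphi-\varphi_0)\,|a_+e^{i\ell\varphi}+a_-e^{-i\ell\varphi}|^2\dd\varphi\ge\frac\pi2\big(|a_+|^2+|a_-|^2\big).
\]
Together with \eqref{fermi} this gives $\Pi\cN_q\Pi\ge c\lambda^{-1}q^2\Pi$.
Moreover, $\cN_q\ge\frac12\Pi\cN_q\Pi-C(1-\Pi)$.
Use $\cN_q\ge\kappa\cN_q$ with a small constant $\kappa$, so that the last term is absorbed by \eqref{gap0}.
Then \eqref{Aq} yields
\[
1-A_q\ge c(1-\Pi)+c\lambda^{-1}q^2\,\Pi-Cq^2 .
\]
For small $\lambda$ this implies the lower bound in \eqref{stab}.\qed

\section{Free Energy and Defects}\label{sec:energy}
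From now on $\lambda$, $T$ and $\psi_*$ are fixed.
A \emph{configuration} is a pair $(U,\psi)$, where $U$ is $\Omega_L$ or $\BR^2$ and $\psi$ is a field.
All fields below obey a common bound on $\sup_z\|\psi\|_z$.
Let $H$ be the operator $H_{\Delta_\psi}$ on $U$.
We view $\rho$ and $g_\omega$ as even functions of $|p|$ and evaluate them at the square root of the Dirichlet or free Laplacian on $U$.
Operators on $L^2(U)$ are extended by zero.
For real $\omega\neq0$ define the bounded operators
\begin{equation}
Y_\omega=g_\omega^{1/2}(H-i\omega)g_\omega^{1/2},\qquad Z_\omega=Y_\omega^*Y_\omega-1_U ,
\end{equation}
and let $\cQ_U$ be the operator on $L^2(\BR^2;\fh)$ with quadratic form
\begin{equation}
\langle\psi,\cQ_U\psi\rangle=\iint_{U^2}|\psi|^2-\frac12\int\big\|g_\omega^{1/2}\Delta_\psi g_\omega^{1/2}\big\|_2^2\dd\nu(\omega).
\end{equation}
Under the Fourier transform in the center of mass, $\cQ:=\cQ_{\BR^2}$ becomes multiplication by $1-A_q$.
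Let $\Lambda(t)=t-\ln(1+t)\ge0$.
For $U=\Omega_L$ we define the energy density
\begin{equation}
\cE_z(\psi)=Q_z+S_z,\qquad Q_z=\re\langle1_z\psi,\cQ_{\Omega_L}\psi\rangle,\qquad S_z=\frac14\int\Tr1_z\Lambda(Z_\omega)\dd\nu(\omega).
\end{equation}
It vanishes unless $z$ is within distance $2$ of $\Omega_L$, and sums of $\cE_z$, $Q_z$ or $S_z$ run over these sites only.
Complex conjugation of $\psi$ turns $Z_\omega$ into $\overline{Z_{-\omega}}$, so $\cE_z(\overline\psi)=\cE_z(\psi)$.

\begin{lemma}\label{lem:identity}
The difference $F(\psi)-\sum_z\cE_z(\psi)$ does not depend on $\psi$.
\end{lemma}

Next we explain in which sense these objects are local.
For two configurations $(U,\psi)$ and $(U',\psi')$ let
\[
\eps_y=\|\psi-\psi'\|_y+1_{U\ne U'}1_{d(y)\le2},\qquad y\in\BZ^2 .
\]
An operator $A$ depending on the configuration is called \emph{local} if for every $N$
\begin{equation}\label{local}
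\|1_zA1_{z'}\|\le C_N\jp{z-z'}^{-N},\qquad\|1_z(A-A')1_{z'}\|\le C_N\sum_y\jp{z-y}^{-N}\eps_y\jp{y-z'}^{-N}.
\end{equation}
It is called \emph{HS-local} if this holds with Hilbert-Schmidt norms.
For $\omega_0>0$ let $S_z^<$ be the part of $S_z$ coming from $|\omega|<\omega_0$, and let $\cE_z^>=\cE_z-S_z^<$.
The following lemma is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item $\jp\omega Z_\omega$ is HS-local uniformly in $\omega$, and
\[
cZ_\omega^2\le\Lambda(Z_\omega)\le C\ln(2+|\omega|^{-1})Z_\omega^2 .
\]
\item $\cQ_U$ is local.
\item $|\cE_z^>(\psi)-\cE_z^>(\psi')|\le C(\omega_0)\sum_y\jp{z-y}^{-6}\|\psi-\psi'\|_y$.
\item If $G$ is smooth and $G'$ has compact support, then $G(H)-G_\infty$ is HS-local, where $G_\infty=\diag(G(+\infty),G(-\infty))1_U$.
\end{enumerate}
\end{lemma}

In particular, $|\cE_z|\le C$.
We measure defects by the distance to the two circles
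\[
\cM_+=\{e^{i\theta}\psi_*:\theta\in\BR\},\qquad\cM_-=\overline{\cM_+},\qquad\cM=\cM_+\cup\cM_-\subset\fh .
\]
Namely, we set
\begin{equation}
b_z(\psi)=\min_{\phi\in\cM}\int_{C_z^*}\|\psi(X)-\phi\|^2\dd X,\qquad B_t(\psi)=\sum_{d(z)>t}b_z(\psi),
\end{equation}
and
\begin{equation}
\beta_z(\psi)=\sum_y\jp{z-y}^{-6}b_y(\psi)+\jp{d(z)}^{-6}.
\end{equation}
Let $\phi_z$ attain the minimum in $b_z$.
For neighboring sites $\|\phi_z-\phi_{z'}\|\le b_z^{1/2}+b_{z'}^{1/2}$.
Hence, for a shortest lattice path $\pi(z,y)$ from $z$ to $y$,
\begin{equation}\label{chain}
\|\psi-\phi_z\|_y\le2\sum_{y'\in\pi(z,y)}b_{y'}^{1/2}.
\end{equation}
All points of this path satisfy $|y'-z|\le|y-z|$.
Comparing $(\Omega_L,\psi)$ with the constant configuration $(\BR^2,\phi_z)$, we therefore have
\begin{equation}\label{compare}
\Big(\sum_y\jp{z-y}^{-9}\eps_y\Big)^2\le C\beta_z .
\end{equation}

Below, $L$ is large, and $t\ge0$ and $w\ge1$ satisfy $t+w\le\sqrt L$.
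Constants do not depend on $t$ and $w$.
As long as $t$ is at most a small multiple of $L$, a layer $t<d\le t+1$ contains $O(L)$ sites.
Since $b_y$ is bounded, it follows that
\begin{equation}\label{sumbeta}
\sum_{d(z)>t+w}\beta_z\le CB_t+CL/w .
\end{equation}

For a constant configuration $(\BR^2,\phi)$, all operators are Fourier multipliers.
If $\phi=a_+\psi_*+a_-\overline{\psi_*}$, then
\begin{equation}\label{Zconst}
Z_\omega=g_\omega^2\,\rho\,\big(|a_+e^{i\ell\varphi}+a_-e^{-i\ell\varphi}|^2-1\big),
\end{equation}
which vanishes for $\phi\in\cM$.
Lemma~\ref{lem:local}(i) and \eqref{compare} thus give $\|1_zZ_\omega\|_2^2\le C\jp\omega^{-2}\beta_z$ for $(\Omega_L,\psi)$, and
\begin{equation}\label{Supper}
0\le S_z\le C\beta_z,\qquad0\le S_z^<\le C\kappa(\omega_0)\beta_z,\qquad\kappa(\omega_0)=\int_{|\omega|<\omega_0}\ln(2+|\omega|^{-1})\dd\nu .
\end{equation}
Note that $\kappa(\omega_0)\to0$ as $\omega_0\to0$.
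The main result of this section is that in the interior, energy and defects are comparable.

\begin{lemma}\label{lem:twosided}
Let $t\ge w\ge1$ and $\chi_z=\min\{1,(d(z)-t)_+/w\}$. Then
\begin{equation}
cB_{t+2w}(\psi)-CL/w\le\sum_z\chi_z^2\,\cE_z(\psi)\le CB_{t-w}(\psi)+CL/w .
\end{equation}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:identity}}
We drop the index $\omega$, and denote by $Y_0,Z_0$ the operators for $\psi=0$.
Both $Z_0=-g^2\rho$ and $Y-Y_0=g^{1/2}\bD g^{1/2}$ are trace class.
Since $g^{1/2}Y_0^{-1}g^{1/2}=(H_0-i\omega)^{-1}$,
\[
\big|\det\big(1+\bD(H_0-i\omega)^{-1}\big)\big|^2=|\det(YY_0^{-1})|^2=\frac{\det(1+Z)}{\det(1+Z_0)} .
\]
Now $\ln\det(1+Z)=\Tr Z-\Tr\Lambda(Z)$.
As $Y_0$ is diagonal and $Y-Y_0$ is off-diagonal,
\[
\Tr(Z-Z_0)=\Tr(Y-Y_0)^2=2\|g^{1/2}\Delta_\psi g^{1/2}\|_2^2 .
\]
Inserting this into \eqref{det} gives $F(\psi)-F(0)=\sum_z\big(\cE_z(\psi)-\cE_z(0)\big)$.\qed

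\subsection{Proof of Lemma~\ref{lem:twosided}}
Define $\tilde b_z\le b_z$ and $\tilde\beta_z$ like $b_z$ and $\beta_z$, with $\cM$ replaced by $\Ran\Pi$.
The estimates \eqref{chain}--\eqref{sumbeta} hold for them as well.

\textbf{The quadratic form:}
Let $\chi=\sum_z\chi_z1_z$.
By Lemma~\ref{lem:local}(ii), replacing $\cQ_{\Omega_L}$ by $\cQ$ changes $\sum_z\chi_z^2Q_z$ by $O(L/w)$.
Furthermore,
\[
\re\langle\chi^2\psi,\cQ\psi\rangle-\langle\chi\psi,\cQ\chi\psi\rangle=\frac12\sum_{z,z'}(\chi_z-\chi_{z'})^2\re\langle1_z\psi,\cQ1_{z'}\psi\rangle=O(L/w),
\]
because $\sum_z(\chi_z-\chi_{z+y})^2\le C|y|^2L/w$.
By \eqref{stab} and Plancherel's theorem, for square integrable $\psi'$ the form $\langle\psi',\cQ\psi'\rangle$ is comparable to
\[
\int\|(1-\Pi)\psi'(X)\|^2\dd X+\iint_{|X-X'|\le R}\|\psi'(X)-\psi'(X')\|^2\dd X\dd X'
\]
for any fixed $R$.
Taking $R=1$ and $R=5$ shows that it is comparable to $\sum_z\tilde b_z(\psi')$.
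Finally, $\tilde b_z(\chi\psi)^{1/2}-\chi_z\tilde b_z(\psi)^{1/2}$ is $O(1/w)$, and it vanishes for all but $O(Lw)$ sites.
In total,
\begin{equation}\label{Qtwo}
c\sum_z\chi_z^2\tilde b_z-CL/w\le\sum_z\chi_z^2Q_z\le C\sum_z\chi_z^2\tilde b_z+CL/w .
\end{equation}
The upper bound of the lemma follows from \eqref{Qtwo}, \eqref{Supper} and \eqref{sumbeta}.

\textbf{The remainder:}
Let $\tilde\phi_z=a_+\psi_*+a_-\overline{\psi_*}$ attain the minimum in $\tilde b_z$, and let $Z_\omega'$ belong to $(\BR^2,\tilde\phi_z)$.
Since $\ell\ne0$, \eqref{Zconst} gives
\[
\int\|1_zZ_\omega'\|_2^2\dd\nu=c\Big[\big(|a_+|^2+|a_-|^2-1\big)^2+2|a_+|^2|a_-|^2\Big]\ge c\dist(\tilde\phi_z,\cM)^2 .
\]
By Lemma~\ref{lem:local}(i) and \eqref{compare}, the left side is at most $C(S_z+\tilde\beta_z)$.
Thus
\[
b_z\le2\tilde b_z+18\dist(\tilde\phi_z,\cM)^2\le C(S_z+\tilde\beta_z).
\]
Summing over $d(z)>t+2w$ and using \eqref{sumbeta} for $\tilde\beta_z$, we obtain
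\[
B_{t+2w}\le C\sum_z\chi_z^2(S_z+\tilde b_z)+CL/w .
\]
Together with \eqref{Qtwo} this is the lower bound.\qed

\section{Proof of Theorem~\ref{thm1}}\label{sec:thm1}
Let $\psi=\psi_L$.
By Lemmas~\ref{lem:apriori} and~\ref{lem:identity}, it minimizes $\sum_z\cE_z$.
Apply Lemma~\ref{lem:twosided} with $t=w=1$ to $\psi$ and to the constant field $\psi_*$, which has no defects.
Only $O(L)$ sites with $\chi_z<1$ contribute to the energy, so
\[
cB_3(\psi)-CL\le\sum_z\cE_z(\psi)\le\sum_z\cE_z(\psi_*)\le CL .
\]
Hence
\begin{equation}\label{B0}
B_0(\psi)\le CL .
\end{equation}
This still allows walls of macroscopic length.
They are excluded by the following lemma.

\begin{lemma}\label{lem:surgery}
For every $\eps>0$ there is a $W$ such that $B_W(\psi_L)\le\eps L$ for all large $L$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Define $\sigma(z)=\pm1$ by $\phi_z\in\cM_\pm$, and extend $\sigma$ to a function that is constant on each $C_z$.
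The two circles have positive distance.
So if $\sigma$ differs at neighboring sites $z,z'$, then $b_z+b_{z'}\ge c$.
By Lemma~\ref{lem:surgery}, the total variation of $x\mapsto\sigma(Lx)$ on any compact subset of $\Omega$ tends to zero.
Exhaust $\Omega$ by connected smooth subdomains and apply the Poincar\'e inequality for functions of bounded variation.
This gives signs $\sigma_L$ with
\begin{equation}\label{onesign}
\#\{z\in\Omega_L\cap\BZ^2:\sigma(z)\ne\sigma_L\}=o(L^2).
\end{equation}
For $X\in C_z$, \eqref{chain} bounds the square bracket in Theorem~\ref{thm1} by
\[
C_R\Big(1_{\sigma(z)\neq\sigma_L}+\sum_{|y-z|\le R+2}b_y\Big).
\]
The claim follows from \eqref{B0} and \eqref{onesign}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:surgery}}
Let $w$ be large.
We construct a competitor $\tilde\psi$ and compare its energy with that of $\psi$.

\textbf{Choice of a layer:}
We use De Giorgi's averaging argument.
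There is a $W$, depending on $w$ but not on $L$, and a $t\in[10w^2,W]$ such that
\begin{equation}\label{layer}
\sum_{|d(z)-t|<5w^2}b_z(\psi)\le\frac L{w^7t}.
\end{equation}
Otherwise, summing over $t=10w^2n$ for sufficiently many $n\in\mathbb N$ would contradict \eqref{B0}, since the harmonic series diverges.

For large $L$ we use coordinates $(s,n)$ within distance $2W$ of $\partial\Omega_L$.
Here $s$ is the arc length of the nearest boundary point and $n$ is the signed distance, so that $n=d$ in $\Omega_L$.
In these coordinates the metric is Euclidean up to $O(W/L)$.
Divide $\partial\Omega_L$ into arcs $I_j$ of length between $w^2$ and $2w^2$, and let $X_j$ be the point with $n=t$ above the midpoint of $I_j$.
Call $I_j$ \emph{good} if
\[
\sum_{|z-X_j|<5w^2}b_z(\psi)\le w^{-6},
\]
and \emph{bad} otherwise.
Each site occurs in a bounded number of these sums.
By \eqref{layer}, there are at most $CL/(wt)$ bad arcs.
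If $I_j$ is good, \eqref{chain} and the Schwarz inequality give a $\phi^j\in\cM$ with
\begin{equation}\label{goodarc}
\|\psi-\phi^j\|_z\le Cw^{-2}\qquad\text{for }|z-X_j|\le4w^2 .
\end{equation}
For adjacent good arcs these discs overlap, so the corresponding $\phi^j$ lie on the same circle.

\textbf{The competitor:}
Consider the squares $C_z$ with $-2t\le n(z)\le t$ and $s(z)\in I_j$.
On them we set $\tilde\psi=\overline\psi$ if $I_j$ is good and $\phi^j\in\cM_-$, and $\tilde\psi=\psi$ otherwise.
Further outside, $\tilde\psi=\psi=0$.
The choice between $\psi$ and $\overline\psi$ changes only across the normal segments $-2t\le n\le t$ through the endpoints of bad arcs.
We call these segments \emph{cuts}.
Their total length is at most $CL/w$.

For a good arc, one of $\phi^j$ and $\overline{\phi^j}$ equals $e^{i\theta_j}\psi_*$ with $|\theta_j|\le\pi$.
For a bad arc let $\theta_j=0$.
On the squares with $d(z)>t$ we set $\tilde\psi=e^{i\vartheta(z)}\psi_*$, where $\vartheta=0$ for $d\ge t+w$, and
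\[
\vartheta=\theta_j\min\Big\{1,\frac{\dist(s,\partial I_j)}w\Big\}\Big(1-\frac{d-t}w\Big)\qquad\text{for }s\in I_j,\ t<d<t+w .
\]
This function has Lipschitz constant at most $C/w$.

We estimate the defects of $\tilde\psi$ in three regions.
\begin{itemize}
\item If $d(z)>t+2$, then $b_z(\tilde\psi)\le Cw^{-2}$, and $b_z(\tilde\psi)=0$ for $d(z)>t+w+2$.
The total is $O(L/w)$.
\item If $|d(z)-t|\le2$ and $s(z)$ lies in a good arc, at distance more than $2w$ from its ends, then $b_z(\tilde\psi)\le Cw^{-2}$ by \eqref{goodarc}.
There are at most $CL/w+Cw^2L/(wt)\le CL/w$ other sites with $|d(z)-t|\le2$.
\item If $0<d(z)<t-2$, then $b_z(\tilde\psi)=b_z(\psi)$, except at the $O(L/w)$ sites within distance $3$ of a cut.
\end{itemize}
With \eqref{layer} and \eqref{B0} we conclude that
\begin{equation}\label{Btilde}
B_{t-3w}(\tilde\psi)\le CL/w,\qquad B_0(\tilde\psi)\le CL .
\end{equation}

\textbf{Comparison of energies:}
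Let $\chi$ be the cutoff of Lemma~\ref{lem:twosided} with $t-2w$ in place of $t$.
We use the lower bound of that lemma for $\psi$ and the upper bound for $\tilde\psi$.
Minimality of $\psi$ and \eqref{Btilde} give
\begin{equation}\label{almost}
cB_t(\psi)\le CL/w+\sum_z(1-\chi_z^2)\big(\cE_z(\tilde\psi)-\cE_z(\psi)\big).
\end{equation}
Only sites with $-2\le n(z)<t-w$ contribute.
For such a site let $r_z$ be its distance to the union of the cuts and the curve $d=t$.
On the squares whose centers are within distance less than $r_z$ of $z$, the field $\tilde\psi$ coincides either everywhere with $\psi$ or everywhere with $\overline\psi$.
Since $\cE_z^>$ is invariant under conjugation, Lemma~\ref{lem:local}(iii) gives
\[
\sum_z(1-\chi_z^2)\big|\cE_z^>(\tilde\psi)-\cE_z^>(\psi)\big|\le C(\omega_0)\sum_{-2\le n(z)<t-w}\jp{r_z}^{-4}\le C(\omega_0)L/w .
\]
For the low frequencies, $S_z^<(\psi)\ge0$, while $\sum_zS_z^<(\tilde\psi)\le C\kappa(\omega_0)L$ by \eqref{Supper}, \eqref{sumbeta} and \eqref{Btilde}.
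Thus \eqref{almost} implies
\[
B_W(\psi)\le B_t(\psi)\le\big(C(\omega_0)/w+C\kappa(\omega_0)\big)L .
\]
Choose first $\omega_0$ small and then $w$ large.\qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:thm2}
In this section $H=H_L$, and $\beta_z$ refers to $\psi_L$.
By \eqref{sumbeta} and \eqref{B0}, the sum of $\beta_z$ over the squares meeting $\Omega_L$ is $O(L)$.

Let $u\in C_c^\infty(-\Xi,\Xi)$.
For a configuration $(\BR^2,\phi)$ with $\phi\in\cM$, the Bogoliubov-de Gennes operator has no spectrum in $(-\Xi,\Xi)$.
Lemma~\ref{lem:local}(iv) and \eqref{compare} therefore give
\begin{equation}\label{ldos}
\|1_zu(H)\|_2^2\le C\beta_z .
\end{equation}
Choosing $u\ge1_I$ and summing over $z$ proves the upper bound in part (ii).
Summing only over $d(z)>2W$ gives at most $CB_W+CL/W$, so part (iii) follows from Lemma~\ref{lem:surgery}.
In particular, $u(H)$ has rank and trace norm $O(L)$ for every $u\in C_c^\infty(-\Xi,\Xi)$.

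Fix the vector field $a$, let $f_j(x)=a_j(x/L)$, and let $f$ be one of the $f_j$.
For $G$ as in Lemma~\ref{lem:local}(iv), locality implies
\begin{equation}\label{comm}
\|[G(H),x_j]\|\le C,\qquad\|[G(H),f]\|+\big\|[x_j,[G(H),f]]\big\|\le C/L .
\end{equation}
Part (i) rests on the following two lemmas.

\begin{lemma}\label{lem:convert}
Let $u\in C_c^\infty(-\Xi,\Xi)$, and let $G$ be smooth with $G'$ of compact support. Then
\[
\Tr u(H)f[G(H),x_j]=\Tr(uG')(H)f[H,x_j]+O(1).
\]
\end{lemma}

\begin{lemma}\label{lem:marker}
Let $G$ be real and smooth, equal to $1$ on $(-\infty,-\Xi/2]$ and to $0$ on $[\Xi/2,\infty)$.
Then $P=G(H)$ satisfies
\begin{equation}\label{marker}
\frac{6i}L\sum_{j=1}^2\Tr(P^2-P)f_j[P,x_j]=-\frac{\sigma_L\ell}{2\pi}\oint_{\partial\Omega}a\cdot\mathrm dx+o(1).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Together, the two lemmas prove \eqref{current} for $u_0=6(G^2-G)G'$, which has integral $1$.
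Every $u\in C_c^\infty(-\Xi,\Xi)$ can be written as $(\int u)u_0+\Phi'$ with $\Phi\in C_c^\infty(-\Xi,\Xi)$.
It thus suffices to show that $\Tr\Phi'(H)f[H,x_j]=O(1)$.
Choose $v\in C_c^\infty(-\Xi,\Xi)$ equal to $1$ near the support of $\Phi$.
Since $\Phi=\Phi v$ and $f$ commutes with $x_j$, we have, omitting the argument $H$,
\[
0=\Tr f[\Phi,x_j]=\Tr vf[\Phi,x_j]+\Tr\Phi f[v,x_j]+\Tr[f,\Phi][v,x_j].
\]
By Lemma~\ref{lem:convert}, the first term is $\Tr\Phi'f[H,x_j]+O(1)$, and the second is $O(1)$ because $\Phi v'=0$.
The third is $O(1)$ by \eqref{comm}, since $[f,\Phi]$ has rank $O(L)$.
This proves (i).

It remains to prove the lower bound in (ii).
The operators $\bD$ and $[\bD,x_j]$ are bounded uniformly in $L$.
Hence every normalized eigenfunction $\Psi$ with eigenvalue in $(-\Xi,\Xi)$ satisfies $\|\nabla\Psi\|\le C$ and $\|[H,x_j]\Psi\|\le C$.
Fix $a$ with $\oint a\cdot\mathrm dx=1$, and choose $0\le u\le1_I$ with $\int u\ge|I|/2$.
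The left side of \eqref{current} is then bounded in absolute value by $CL^{-1}\Tr1_I(H)$, and the claim follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:convert}}
We use the Helffer-Sj\"ostrand calculus with an extension of the type used in \cite{EGS}.
With a cutoff $\chi_0\in C_c^\infty(\BR)$ equal to $1$ near zero and a large integer $m$, let
\[
\tilde G(\zeta)=G(E)+\chi_0(\omega)\sum_{k=1}^mG^{(k)}(E)\frac{(i\omega)^k}{k!},\qquad\zeta=E+i\omega .
\]
The measure $\mathrm dm_G=\pi^{-1}\partial_{\bar\zeta}\tilde G\dd E\dd\omega$ is supported where $E\in\operatorname{supp}G'$, and its density is $O(\min\{1,|\omega|^m\})$.
By the Cauchy-Pompeiu formula, for real $t,t'$,
\[
G(t)-G(t')=\int\big[(t-\zeta)^{-1}-(t'-\zeta)^{-1}\big]\dd m_G .
\]
With $\cR=(H-\zeta)^{-1}$ and $\cR_0=(H_0-\zeta)^{-1}$ this gives
\begin{equation}\label{HS}
\begin{gathered}
G(H)-G(H_0)=-\int\cR\bD\cR_0\dd m_G,\qquad G'(H)=-\int\cR^2\dd m_G,\\
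[G(H),x_j]=-\int\cR[H,x_j]\cR\dd m_G .
\end{gathered}
\end{equation}
Since $\|\nabla\cR\|\le C(|\omega|^{-1}+|\omega|^{-1/2})$, we have
\[
\|[H,x_j]\cR\|+L\|[H,f]\cR\|\le C\big(|\omega|^{-1}+|\omega|^{-1/2}\big),
\]
and all three integrals converge in norm.
Insert the last one into $\Tr u(H)f[G(H),x_j]$ and commute the first resolvent through $f$.
The main term is
\[
-\int\Tr u(H)\cR^2f[H,x_j]\dd m_G=\Tr(uG')(H)f[H,x_j].
\]
As $[f,\cR]=\cR[H,f]\cR$, the error is bounded by
\[
\Tr|u(H)|\;\frac CL\int\big(|\omega|^{-3}+|\omega|^{-2}\big)\dd|m_G|=O(1).
\]
This proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:marker}}
The starting point is the identity
\begin{equation}\label{triple}
\Tr P\big[[P,f],[P,x_j]\big]=3\Tr(P^2-P)\big(f[P,x_j]-x_j[P,f]\big).
\end{equation}
In finite dimensions both sides equal $3\Tr(P^2fPx_j-P^2x_jPf)$, as one sees by expanding the commutators.
In our case $P-G_\infty$ is Hilbert-Schmidt, and $G_\infty=\diag(0,1)$ is a projection commuting with $f$ and $x_j$.
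Both sides of \eqref{triple} are continuous with respect to $P-G_\infty$ in Hilbert-Schmidt norm, and with respect to $f$ and $x_j$ in $L^\infty(\Omega_L)$.
We may thus assume that $P-G_\infty$ has finite rank and that $f$ and $x_j$ are step functions, which reduces \eqref{triple} to finite dimensions.

The operator $P^2-P$ has trace norm $O(L)$, and $\Tr(P^2-P)[P,fx_j]=0$.
Since $[P,fx_j]=f[P,x_j]+[P,f]x_j$, \eqref{comm} shows that the right side of \eqref{triple} equals
\[
6\Tr(P^2-P)f[P,x_j]+O(1).
\]

On the left side of \eqref{triple} insert $1=\sum_z1_z$, and in the term belonging to $z$ expand $f=f_j$ to first order around $z$.
As $P-G_\infty$ is HS-local, each remainder is $O(L^{-2})$.
Hence the left side of \eqref{marker} equals
\begin{equation}\label{riemann}
\frac1{L^2}\sum_z(\partial_1a_2-\partial_2a_1)(z/L)\,m_z+O(L^{-1}),\qquad m_z=i\Tr1_zP\big[[P,x_1],[P,x_2]\big].
\end{equation}
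The operators $[P,x_k]$ are HS-local.
By \eqref{compare}, $m_z$ differs by at most $C\beta_z^{1/2}$ from its value for $(\BR^2,\phi_z)$.
By the Schwarz inequality, these errors contribute $O(L^{-1/2})$ to \eqref{riemann}.

For $(\BR^2,\phi)$ with $\phi\in\cM_\sigma$, the symbol of the Bogoliubov-de Gennes operator is $E(p)\,\mathbf n(p)\cdot\boldsymbol\tau$, where $\boldsymbol\tau$ are the Pauli matrices and $\mathbf n$ is a unit vector.
The azimuth of $\mathbf n$ is $-\sigma\ell\varphi$ plus a constant, modulo $\pi$.
Its third component is the radial function $n_3=\xi/E$, which equals $-1$ at $p=0$ and tends to $1$ at infinity.
Thus $\mathbf n\cdot(\partial_1\mathbf n\times\partial_2\mathbf n)\dd p=\sigma\ell\dd n_3\wedge\mathrm d\varphi$.
We have $P=\frac12(1-\mathbf n\cdot\boldsymbol\tau)$ and $[P,x_k]=-i\partial_kP$, so the value of $m_z$ for this configuration is
\begin{equation}\label{chern}
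-i\int\operatorname{tr}P[\partial_1P,\partial_2P]\,\frac{\mathrm dp}{4\pi^2}=-\frac1{8\pi^2}\int\mathbf n\cdot(\partial_1\mathbf n\times\partial_2\mathbf n)\dd p=-\frac{\sigma\ell}{2\pi}.
\end{equation}
By \eqref{onesign}, we may replace $\sigma(z)$ by $\sigma_L$ in \eqref{riemann}.
What remains is a Riemann sum for
\[
-\frac{\sigma_L\ell}{2\pi}\int_\Omega(\partial_1a_2-\partial_2a_1)\dd x,
\]
and Green's theorem gives \eqref{marker}.\qed

\section{Proofs of Auxiliary Lemmas}\label{sec:aux}
It remains to prove Lemma~\ref{lem:local}.
We first collect some general rules.

\subsection{Calculus of local operators}
\textbf{Products:}
Sums, adjoints and products of local operators are local, and a product is HS-local if one of its factors is.
This follows from $AB-A'B'=(A-A')B+A'(B-B')$ and the bound
\[
\sum_y\jp{z-y}^{-N}\jp{y-z'}^{-N}\le C_N\jp{z-z'}^{-N},\qquad N\ge3 .
\]
In the same way, if $A$ and $B$ are both HS-local, then
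\begin{equation}\label{trcomp}
|\Tr1_z(AB-A'B')|\le C_N\sum_y\jp{z-y}^{-N}\eps_y .
\end{equation}
The operator $\bD$ is HS-local by its definition.

\textbf{Inverses:}
Let $A$ be local and invertible on $U$, with $\|A^{-1}\|\le b$.
Then $A^{-1}$ is local, with constants $C_N$ that are polynomials in $b$.
Indeed, the first bound in \eqref{local} holds for all $N$ if and only if all iterated commutators with the components of $\sum_zz1_z$ are bounded.
This property passes to the inverse by the Leibniz rule.
The second bound follows from the resolvent identity for $A+1_{\BR^2\setminus U}$.

\textbf{Functions of the Laplacian:}
Suppose that $A$ does not depend on $\psi$ and satisfies the first bound in \eqref{local}.
Then the second bound follows once $\|1_z(A-A')\|\le C_N\jp{d(z)}^{-N}$ for all $N$.
To see this, keep in the sum a single site $y$ with $d(y)\le2$ and $|y-z|\le d(z)+1$.

Let $f$ be an even function on $\BR$ that is bounded together with all its derivatives.
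Then $f(\sqrt{-\nabla^2})$ is local, by the finite propagation speed argument of \cite{CGT}.
Namely, a smooth cutoff of the Fourier transform of $f$ to $[-r,r]$ produces an even function $f_r$ with $\|f-f_r\|_\infty\le C_Nr^{-N}\|f^{(N)}\|_\infty$.
The operator $f_r(\sqrt{-\nabla^2})$ is a superposition of wave propagators $\cos(t\sqrt{-\nabla^2})$ with $|t|\le r$.
It therefore has range at most $r$, and it is the same for $U=\Omega_L$ and $U=\BR^2$ on functions supported in $\{d>r\}$.

The operator $(1-\nabla^2)^{-1}$ is HS-local.
Indeed, the free kernel $(2\pi)^{-1}K_0(|x-y|)$ is locally square integrable and decays exponentially.
By the maximum principle, the Dirichlet kernel is non-negative and smaller than the free one, and their difference is at most $(2\pi)^{-1}K_0(d(x))$.
Consequently $f(\sqrt{-\nabla^2})$ is HS-local whenever $(1+t^2)f(t)$ is bounded together with all its derivatives.

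\subsection{Proof of Lemma~\ref{lem:local}}
By Lemma~\ref{lem:bulk}(i), as a function of $t=|p|$ we have $g_\omega^{-2}\ge c(\jp t^4+\omega^2)$.
Hence $|\partial_t^kg_\omega^s|\le C_{k,s}\,g_\omega^s$ for all $k$ and $s$.
It follows that $\jp\omega^{1/2}g_\omega^{1/2}$ and $Y_0=g_\omega(H_0-i\omega)$ are local, and that $\jp\omega g_\omega^2\rho$ is HS-local, all uniformly in $\omega$.
With $Y_1=g_\omega^{1/2}\bD g_\omega^{1/2}$ we have
\[
Z_\omega=-g_\omega^2\rho+Y_0^*Y_1+Y_1Y_0+Y_1^2 ,
\]
so $\jp\omega Z_\omega$ is HS-local.

Next let $E$ vary in a bounded subset of $\BR$, and let $\cR=(H-E-i\omega)^{-1}$.
Let $\omega_1=\operatorname{sgn}(\omega)\jp\omega$ and $\cR_1=(H_0-i\omega_1)^{-1}$.
The operator $B=\bD-E+i(\omega_1-\omega)$ is uniformly bounded, and so are $g_\omega^{-1}\cR_1$ and $g_\omega^{-1/2}\cR_1$.
From $\cR=\cR_1-\cR_1B\cR_1+\cR_1B\cR B\cR_1$ we obtain
\begin{equation}\label{Yinv}
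\|(Y_\omega-Eg_\omega)^{-1}\|=\|g_\omega^{-1/2}\cR g_\omega^{-1/2}\|\le C(1+|\omega|^{-1}).
\end{equation}

\emph{(i)} By \eqref{Yinv} with $E=0$, we have $c\min\{1,\omega^2\}\le1+Z_\omega\le C$.
The two inequalities now follow from
\begin{equation}\label{Lam}
\Lambda(Z_\omega)=Z_\omega^2\int_0^1s\,(1+sZ_\omega)^{-1}\dd s .
\end{equation}

\emph{(ii)} In the variables $(x,y)$,
\[
\cQ_U=1_{U^2}-2\lambda\int V^{1/2}(g_\omega\otimes g_\omega)V^{1/2}\dd\nu .
\]
The factor $V^{1/2}1_z$ restricts both $x$ and $y$ to within distance $2$ of $z$.
The claim follows because $\jp\omega g_\omega$ is local and $\int\jp\omega^{-2}\dd\nu<\infty$.

\emph{(iii)} For $Q_z$ this follows from (ii).
For $|\omega|\ge\omega_0$ the integral in \eqref{Lam} is local, with constants depending only on $\omega_0$.
Thus $\jp\omega^2\Lambda(Z_\omega)$ is a product of two HS-local operators.
Apply \eqref{trcomp} and integrate over $\omega$.

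\emph{(iv)} The diagonal entries of $G(H_0)-G_\infty$ are smooth, even, compactly supported functions of $\sqrt{-\nabla^2}$, so they are HS-local.
By \eqref{Yinv}, the resolvent $\cR=g_\omega^{1/2}(Y_\omega-Eg_\omega)^{-1}g_\omega^{1/2}$ is local with constants $C_N\jp\omega^{-1}(1+|\omega|^{-n})$, where $n$ depends on $N$.
The same is true of $\cR_0$.
Hence $\cR\bD\cR_0$ is HS-local with constants $C_N\jp\omega^{-2}(1+|\omega|^{-2n})$.
For each $N$, choose $m\ge2n$ in the definition of $\tilde G$.
The first formula in \eqref{HS}, which holds for every configuration, then gives \eqref{local} for $G(H)-G(H_0)$ with Hilbert-Schmidt norms.\qed

\end{document}
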